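\documentclass[reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newtheorem{problem}{Problem}[section]

\title{On exponential sums with a generic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The method of Vinogradov \cite{Vin58} and Korobov \cite{Kor58} bounds an exponential sum of length $N$, whose phase $tn^c$ has size $N^\lambda$, by $N^{1-\theta}$ with $\theta$ of order $\lambda^{-2}$. Later work has improved the constant but not the order. Montgomery's conjecture on Weyl sums \cite{Mon94} would give the order $\lambda^{-1}$. We prove that for almost every exponent $c$ one can take $\theta$ of order $\lambda^{-1/2}(\log\lambda)^{-1}$, uniformly in $t$. The same holds with any fixed sequence of bounded coefficients, and hence for sums over primes.

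This follows from a maximal function estimate that is valid for every nondegenerate one-parameter family of phases. The main step is a high frequency decay estimate for families of plane curves with well-distributed jets, in which the gain depends efficiently on the order of tangency.
\end{abstract}

\section{Introduction}

\subsection{Statement of the problem}
Write $e(y)=e^{2\pi i y}$, and let $c$ be a real number that is not a nonnegative integer. We consider the sums
\begin{equation}\label{basicSum}
S=\sum_{N<n\leq N'}e(tn^c),\qquad N\leq N'\leq 2N,\qquad |t|N^c=N^\lambda,
\end{equation}
where $\lambda$ is large and fixed, and $N\to\infty$. A bound $|S|\lesssim N^{1-\theta}$ is called a \emph{saving} of $\theta$. For $c<1$ these are model sums in the theory of exponent pairs \cite{GK91}, and the exponent pair conjecture predicts that every $\theta<1/2$ is admissible.

Van der Corput's method gives a saving that is exponentially small in $\lambda$. The method of Vinogradov \cite{Vin58} and Korobov \cite{Kor58} gives a saving of order $\lambda^{-2}$. After Bourgain--Demeter--Guth \cite{BDG16} and Wooley \cite{Woo19} proved the main conjecture in Vinogradov's mean value theorem, the order remained $\lambda^{-2}$: see the derivative estimate of Heath-Brown \cite{HB17} and its recent refinement by Wang \cite{Wan26}. Montgomery's conjectured form of Weyl's inequality \cite[Chapter 3]{Mon94}, applied to Taylor polynomials on short intervals, would give a saving of order $\lambda^{-1}$. To our knowledge, the published literature contains no improvement in the order of the saving, uniform in $t$, for even one value of $c$. This leaves the following question.

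\begin{problem}\label{mainProblem}
Is there an exponent $c$ for which the sums \eqref{basicSum} admit, for all $t$, a saving of larger order than $\lambda^{-2}$? Can the order $\lambda^{-1}$ be reached?
\end{problem}

We will show that both answers are yes for almost every $c$, and that one can go well beyond $\lambda^{-1}$.

\subsection{Almost every exponent}

\begin{theorem}\label{mainThm}
There is an absolute constant $\kappa>0$ with the following property. For $\lambda\geq2$, put
\[
\sigma(\lambda)=\frac{\kappa}{\lambda^{3/2}\log\lambda}.
\]
Let $(a_n)$ be a bounded sequence of complex numbers. Then for almost every $c\in\RR$ and every $\lambda\geq 2$, there is a constant $C$ so that
\begin{equation}\label{mainBound}
\Big|\sum_{N<n\leq N'}a_n e(tn^c)\Big|\leq C\,\big(|t|N^c\big)^{-\sigma(\lambda)}\,N\log N
\end{equation}
whenever $2\leq N\leq N'\leq 2N$ and $t$ is a real number with $1\leq |t|N^c\leq N^\lambda$.
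\end{theorem}

In the setting of \eqref{basicSum}, this reads
\[
|S|\lesssim N^{1-\kappa/(\sqrt\lambda\,\log\lambda)}\log N.
\]
The point of the theorem is that the exceptional set does not depend on $t$. If $t$ is fixed in advance, then a second moment argument gives essentially square-root cancellation for almost every $c>1$, as in Erd\H{o}s--Koksma \cite{EK49}. In Theorem \ref{mainThm} there are about $N^\lambda$ essentially different values of $t$, and the worst one may be chosen after $c$ is known. The closest earlier results that we know of are due to Wooley \cite{Woo16} and Chen--Shparlinski \cite{CS21}. They bound polynomial Weyl sums for almost every choice of some of the coefficients, uniformly in the others.

Here is a sample consequence of the uniformity in $t$.

\begin{corollary}\label{discrepancyCor}
There is an absolute constant $\kappa'>0$ so that the following holds for almost every $c>1$. For every real $\alpha\neq0$, the sequences $(\alpha n^c)_{n\leq N}$ and $(\alpha p^c)_{p\leq N,\ p\ \mathrm{prime}}$ have discrepancy modulo one
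\[
O_{\alpha,c}\big(N^{-\kappa'/(\sqrt c\,\log 2c)}\big).
\]
\end{corollary}

\begin{remark}
Theorem \ref{mainThm} falls short of the exponent pair conjecture. It does not exhibit a specific exponent $c$, and it says nothing about the phase $t\log n$. We have not tried to optimize $\kappa$, so for $a_n=1$ the theorem improves on the known bounds only when $\lambda$ is large. The exceptional set must depend on $(a_n)$, as the choice $a_n=e(-n^{c_0})$ with $c_0>0$ shows.
\end{remark}

\subsection{Maximal functions and nondegenerate families of phases}
The proof uses only one property of the function $x^c$.

\begin{definition}\label{nondegDefn}
Let $I\subset\RR$ be a compact interval of positive length. A smooth function $\phi\colon[1,2]\times I\to\RR$ is a \emph{nondegenerate family of phases} if for all integers $a,i\geq1$,
\begin{equation}\label{nondeg}
\det\Big(\partial_x^{a+j}\partial_c^{\,l}\phi(x,c)\Big)_{0\leq j,l<i}\neq0\qquad\textrm{on}\ [1,2]\times I.
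\end{equation}
\end{definition}

\begin{example}\label{monomialExample}
Let $\phi(x,c)=x^c$, and suppose that $I$ contains no nonnegative integer. Put $(c)_a=c(c-1)\cdots(c-a+1)$. Then $\partial_c^l\partial_x^a\phi$ is $x^{c-a}$ times a polynomial in $\log x$ with leading term $(c)_a(\log x)^l$. The determinant in \eqref{nondeg} is the Wronskian of these functions, and it equals
\[
(c)_a^{\,i}\ x^{i(c-a)-i(i-1)/2}\prod_{l<i}l!.
\]
Thus $\phi$ is nondegenerate. The same computation shows that $e^{cx}$ is nondegenerate if $0\notin I$.
\end{example}

\begin{definition}
Given $\phi$, coefficients $(a_n)$, and numbers $N\geq2$ and $T\geq1$, define the maximal function
\[
M_{N,T}(c)=\sup_{T\leq|t|\leq2T}\ \max_{N\leq N'\leq 2N}\Big|\sum_{N<n\leq N'}a_n\, e\big(t\phi(n/N,c)\big)\Big|,\qquad c\in I.
\]
\end{definition}

\begin{theorem}\label{maximalThm}
There is an absolute constant $\kappa_0>0$ so that the following holds. Let $\phi$ be a nondegenerate family of phases and let $\lambda\geq2$. If $|a_n|\leq1$ and $1\leq T\leq N^\lambda$, then
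\[
\Vert M_{N,T}\Vert_{L^2(I)}\leq C_{\phi,\lambda}\, N\,T^{-\kappa_0/(\lambda^{3/2}\log\lambda)}.
\]
\end{theorem}

Some hypothesis on $\phi$ is needed, as the next example shows.

\begin{example}
Let $\phi(x,c)=cx^2$, $I=[1,2]$, $a_n=1$, and $T\geq N^2$. For every $c\in I$ there is a $t\in[T,2T]$ with $tc/N^2\in\ZZ$. Hence $M_{N,T}(c)\geq N-1$ on all of $I$.
\end{example}

We do not know the correct dependence on $\lambda$.

\begin{problem}
For almost every $c$, do the sums \eqref{basicSum} admit a saving that is bounded below independently of $\lambda$?
\end{problem}

\subsection{From exponential sums to families of curves}
We give an informal outline of the proof. Choose $t=t(c)$ to nearly attain the supremum, and raise the sum to a power $m$ of order $\lambda$. After expanding, we must estimate the average over $x_1,\ldots,x_m$ of
\[
\Big|\int b(c)\,e\big(t(c)f(c)\big)\,dc\Big|,\qquad f(c)=\phi(x_1,c)+\cdots+\phi(x_m,c),
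\]
where $|b|\leq1$. This is the integral, along the graph of $f$, of one function on the plane that has frequency about $T$. We thus have a question about averages over a family of plane curves, and these curves may be tangent to high order. We use three known results.
\begin{itemize}
\item The decoupling theorem of Bourgain, Demeter, and Guth \cite{BDG16}. It shows that the jets of the functions $f$ are well distributed up to an order $K\sim\sqrt\lambda$, but only at a scale much coarser than $1/T$.
\item Zahl's Kakeya-type estimate for curves \cite{Zah26}. Its dual Lebesgue exponent is linear in the degree of the curves, but it gives no decay in the frequency.
\item The local smoothing estimate of Chang, Chen, Guo, Shen, Yang, and Zahl \cite{CCGSYZ26}. It gives decay, but its Lebesgue exponent is quadratic in the degree.
\end{itemize}
Because of the quadratic exponent, a direct application of local smoothing in degree $K$ leads only to a saving of order $\lambda^{-1}$. We instead halve the effective degree about $\log K$ times, by passing to shorter intervals. At each stage we apply Zahl's estimate to the curves with a prescribed coarse jet of order $i$, and only at scales where the curves look like polynomials of degree $O(i)$. The loss is then proportional to $i$, and so is the gain from prescribing the jet. Local smoothing is used once, at the end, in bounded degree.

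The pairing of a geometric estimate with high frequency decay goes back to Bourgain \cite{Bou86}. The evaluation maps $f\mapsto f(c)$ form a restricted family of projections; for this point of view see K\"aenm\"aki--Orponen--Venieri \cite{KOV17} and Gan--Guo--Wang \cite{GGW22}.

\subsection{Structure of the paper}
In Section \ref{curvesSection} we state the two estimates for curves and adapt them to measures. In Section \ref{decaySection} we prove the high frequency decay estimate, Proposition \ref{decayProp}, which is the main new step. In Section \ref{jetsSection} we verify its hypothesis for sums of phases. Theorem \ref{maximalThm} is proved in Section \ref{maximalSection}. Theorem \ref{mainThm} and Corollary \ref{discrepancyCor} are proved in Section \ref{finalSection}.

We write $\Vert f\Vert_J=\sup_J|f|$, and $\mathcal F^k_B(J)$ for the set of smooth real functions with $\Vert f^{(l)}\Vert_J\leq B$ for $0\leq l\leq k$; we always take $B\geq1$. All measures on spaces of functions are nonnegative and finitely supported, and $\Vert\nu\Vert$ denotes total mass. Implicit constants may depend on $k,K,B,\eps,\lambda$, and $\phi$. They do not depend on the scales or on the measures.

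\section{Two estimates for families of plane curves}\label{curvesSection}
For $w\in\RR^{k+1}$, write $P_w(s)=w_0+w_1s+\cdots+w_ks^k$. Let $\mathcal P_{k,B}=\{P_w\colon w\in[-B,B]^{k+1}\}$. We identify a polynomial with its vector of coefficients.

\subsection{A Kakeya-type estimate}
Let $P^\rho$ denote the $\rho$-neighbourhood of the graph of $P$ over $[0,1]$. The following is \cite[Theorem 1.11]{Zah26}, applied to the family $\mathcal P_{k,B}$.

\begin{theorem}[\cite{Zah26}]\label{ZahlThm}
Let $k\geq1$ and $\eps>0$, and let $\rho>0$ be sufficiently small depending on $k,B,\eps$. Let $F\subset\mathcal P_{k,B}$, and suppose that each ball of radius $r\geq\rho$ in $C^k([0,1])$ contains at most $r/\rho$ elements of $F$. Then
\[
\int_{\RR^2}\Big(\sum_{P\in F}1_{P^\rho}\Big)^{1+1/k}\leq\rho^{1-\eps}\,\#F.
\]
\end{theorem}

We need a version for measures on smooth functions.

\begin{lemma}\label{kakeyaLem}
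Let $k\geq1$, $A>0$, and $0<\rho\leq1$. Let $J$ be an interval with $|J|^{k+1}\leq\rho$. Let $\nu$ be a measure on $\mathcal F^{k+1}_B(J)$ such that
\begin{equation}\label{ballCond}
\nu\{f\colon\Vert f-g\Vert_J\leq r\}\leq Ar\qquad\textrm{for all}\ g\in C(J)\ \textrm{and}\ r\geq\rho.
\end{equation}
Put $D(c,f)=\nu\{g\colon|g(c)-f(c)|\leq\rho\}$. Then for every $\eps>0$,
\begin{equation}\label{kakeyaConclusion}
\frac1{|J|}\int_J\int D(c,f)^{1/k}\,d\nu(f)\,dc\lesssim\rho^{-\eps}(A\rho)^{1/k}\Vert\nu\Vert.
\end{equation}
\end{lemma}
\begin{proof}
Since $D\leq\Vert\nu\Vert\leq AB$, we may suppose that $\rho$ is small.

\medskip
\noindent{\bf Step 1.} Suppose that $J=[0,1]$ and that $\nu$ is a measure on $\mathcal P_{k,B}$ satisfying \eqref{ballCond}. We claim that $H=\int1_{P^\rho}\,d\nu(P)$ satisfies
\begin{equation}\label{HBound}
\int H^{1+1/k}\lesssim\rho^{1-\eps}(A\rho)^{1/k}\Vert\nu\Vert.
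\end{equation}
We will write $\nu$ as an average of sets to which Theorem \ref{ZahlThm} applies, using the standard device of systematic sampling.

Tile $[-B,\infty)^{k+1}$ by nested grids of half-open cubes of side $2^j\rho$, $j\geq0$. Since norms on $\RR^{k+1}$ are equivalent, there is a constant $C_0=C_0(k)$ with two properties. A grid cube of side $r$ has measure at most $C_0Ar$. The elements of $\mathcal P_{k,B}$ in a $C^k$ ball of radius $r\geq\rho$ are covered by $C_0$ grid cubes of side at most $r$.

Let $M$ be a large integer depending on $k$. Sort the cubes of side $\rho$ into $M^{k+1}$ classes according to their position modulo $M$. It suffices to prove \eqref{HBound} when $\nu$ is supported on one class. Distinct cubes of side $\rho$ that carry mass are then at least $(M-1)\rho$ apart.

Order the support of $\nu$ so that the points in each grid cube are consecutive. Laying their masses end to end gives a map $\pi\colon[0,\Vert\nu\Vert)\to\mathcal P_{k,B}$ that pushes Lebesgue measure forward to $\nu$, and under which the preimage of each grid cube is an interval. Put $L=MA\rho$. For $\omega\in[0,L)$, let $F_\omega$ consist of the points $\pi(\omega+jL)$, where $j\geq0$ is an integer and $\omega+jL<\Vert\nu\Vert$.

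A grid cube of side $r$ receives at most $C_0r/(M\rho)+1$ of these points. If $M>C_0$, then a cube of side $\rho$ receives at most one, and in particular the points are distinct. A $C^k$ ball of radius $r$ contains at most $C_0^2r/(M\rho)+C_0$ of them. This is at most $r/\rho$ if $r\geq2C_0\rho$ and $M\geq2C_0^2$. If $\rho\leq r<2C_0\rho$ and $M$ is large enough, then the ball contains at most one point, by the separation of the cubes. Thus Theorem \ref{ZahlThm} applies to each $F_\omega$.

We have $H=\int_0^L\sum_{P\in F_\omega}1_{P^\rho}\,d\omega$ and $\int_0^L\#F_\omega\,d\omega=\Vert\nu\Vert$. By H\"older's inequality,
\[
\int H^{1+1/k}\leq L^{1/k}\int_0^L\rho^{1-\eps}\#F_\omega\,d\omega=L^{1/k}\rho^{1-\eps}\Vert\nu\Vert.
\]
This proves \eqref{HBound}.

\medskip
\noindent{\bf Step 2.} In general, write $c=c_J+s|J|$, where $c_J$ is the left endpoint of $J$. In the variable $s$, the Taylor polynomial of $f$ of degree $k$ belongs to $\mathcal P_{k,B}$, and it differs from $f$ by at most $B\rho$. The image of $\nu$ under this map satisfies \eqref{ballCond} with $2A$ in place of $A$ and $\rho'=(B+3)\rho$ in place of $\rho$. Let $H$ be the function from Step 1 for this image and the scale $\rho'$. Then
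\[
\nu\{g\colon|g(c)-y|\leq2\rho\}\leq H(s,y).
\]
In particular, $D(c,f)\leq H(s,y)$ whenever $|y-f(c)|\leq\rho$. Hence
\[
2\rho\int D(c,f)^{1/k}d\nu(f)\leq\int_\RR H(s,y)^{1/k}\,\nu\{f\colon|f(c)-y|\leq\rho\}\,dy\leq\int_\RR H(s,y)^{1+1/k}dy.
\]
Integrating in $s$ and using \eqref{HBound} gives \eqref{kakeyaConclusion}.
\end{proof}

\subsection{A local smoothing estimate}
Let $\Delta_j$ denote the Littlewood--Paley projection on $\RR^2$ to frequencies of size about $2^j$.

\begin{theorem}[\cite{CCGSYZ26}]\label{smoothingThm}
Let $k\geq2$, $p=k(k+1)$, and $\chi\in C_c^\infty(\RR\times\RR^{k+1})$. Define
\[
\mathcal AF(w)=\int F\big(s,P_w(s)\big)\chi(s,w)\,ds.
\]
Then for all $\eps>0$ and $j\geq0$,
\[
\Vert\mathcal A\Delta_jF\Vert_{L^p(\RR^{k+1})}\leq C_{k,\chi,\eps}\,2^{-j(k/p-\eps)}\Vert F\Vert_{L^p(\RR^2)}.
\]
\end{theorem}

This is the case $d=k-1$ of \cite[Theorem 2.1]{CCGSYZ26}; earlier estimates of this type appear in \cite{LLO25,CGY23}. The hypothesis of that theorem is that the matrix $(\partial_s^l\partial_{w_n}P_w(s))_{0\leq l,n\leq k}$ is invertible. This holds at every point, since the matrix is triangular with diagonal entries $l!$. The theorem is stated there for cutoffs supported near the origin, and the version above follows by translation and a partition of unity.

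\begin{lemma}\label{smoothingLem}
Let $k\geq2$, $p=k(k+1)$, and $0<\delta\leq1$. Let $J$ be an interval with $|J|^{k+1}\leq\delta^2$. Let $\nu$ be a measure on $\mathcal F_B^{k+1}(J)$ with $\Vert\nu\Vert\leq1$ and
\[
\nu\{f\colon\Vert f-g\Vert_J\leq\delta\}\leq A\delta\qquad\textrm{for all}\ g\in C(J).
\]
Let $b\colon J\to\mathbb C$ and $t\colon J\to\RR$ be measurable, with $|b|\leq1$ and $B^{-1}\leq\delta|t|\leq B$. Then for every $\eps>0$,
\[
\int\Big|\frac1{|J|}\int_Jb(c)\,e\big(t(c)f(c)\big)\,dc\Big|\,d\nu(f)\lesssim(\delta^{-\eps}A+\delta)^{1/p}.
\]
\end{lemma}
\begin{proof}
We may suppose that $\delta$ is small. Rescale $J$ to $[0,1]$, and replace each $f$ by its Taylor polynomial of degree $k$. This changes $f$ by $O(\delta^2)$ and the phase by $O(\delta)$. We may therefore suppose that $\nu$ is a measure on $[-B,B]^{k+1}$ that gives mass $O(A\delta)$ to each ball of radius $\delta$. We must estimate $\int|E|\,d\nu$, where
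\[
E(w)=\int_0^1b(s)\,e\big(t(s)P_w(s)\big)\,ds.
\]

Let $W=[-B-1,B+1]^{k+1}$. Choose $\chi$ equal to $1$ on $[0,1]\times W$, and choose $\psi\in C_c^\infty(\RR)$ equal to $1$ at all the values $P_w(s)$ with $(s,w)\in[0,1]\times W$. Put
\[
F(s,y)=1_{[0,1]}(s)\,b(s)\,e(t(s)y)\,\psi(y).
\]
Then $E=\mathcal AF$ on $W$, and $\Vert F\Vert_p\lesssim1$. If $|\xi|\leq(2B\delta)^{-1}$, then $|\widehat F(\xi)|\leq\sup_s|\widehat\psi(\xi_2-t(s))|$, which is $O_n(\delta^n)$ for every $n$. So the frequencies below a small multiple of $\delta^{-1}$ contribute $O(\delta^k)$ to $\mathcal AF$. The operator $\mathcal A$ is bounded on $L^p$, as one sees by integrating first in $w_0$. We may thus sum Theorem \ref{smoothingThm} over $2^j\gtrsim\delta^{-1}$, and we obtain
\begin{equation}\label{EBound}
\int_W|E|^p\,dw\lesssim\delta^{k-\eps}.
\end{equation}

The function $E$ is bounded by $1$, and its Fourier transform is supported in a ball of radius $O(\delta^{-1})$. Hence $E=E*\varphi_\delta$, where $\varphi_\delta=\delta^{-k-1}\varphi(\cdot/\delta)$ for a fixed even Schwartz function $\varphi$. By H\"older's inequality, $|E|^p\lesssim|E|^p*|\varphi_\delta|$. The function $|\varphi_\delta|*\nu$ is $O(A\delta^{-k})$ everywhere, and its integral over the complement of $W$ is $O(\delta)$. By \eqref{EBound},
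\[
\int|E|^p\,d\nu\lesssim\int|E|^p\,(|\varphi_\delta|*\nu)\,dw\lesssim\delta^{-\eps}A+\delta.
\]
Since $\Vert\nu\Vert\leq1$, the lemma follows from H\"older's inequality.
\end{proof}

\section{High frequency decay for curves with well-distributed jets}\label{decaySection}
In this section $h\geq6$ is an integer and $K=2^h$. The number $\eta\leq1/2$ is a power of $2$, and $J_0$ is a closed interval of length $\eta$ with left endpoint $c_0$.

\begin{definition}\label{cellDefn}
A \emph{cell of order $i$} is a set of functions of the form
\[
\big\{f\colon f^{(l)}(c_0)\in[y_l\eta^6,(y_l+1)\eta^6)\ \textrm{for}\ 0\leq l<i\big\},\qquad y\in\ZZ^i.
\]
We write $Q_i(f)$ for the cell of order $i$ that contains $f$.
\end{definition}

\begin{proposition}\label{decayProp}
Let $\mu$ be a probability measure on $\mathcal F_B^{4K+1}(J_0)$ such that
\begin{equation}\label{cellHyp}
\mu(Q)\leq B\eta^{3i}\qquad\textrm{for every cell $Q$ of order $i$},\quad 1\leq i\leq K.
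\end{equation}
Let $b\colon J_0\to\mathbb C$ and $t\colon J_0\to\RR$ be measurable, with $|b|\leq1$ and $B^{-1}\leq\eta^K|t|\leq B$. Then
\begin{equation}\label{decayConclusion}
\int\Big|\frac1\eta\int_{J_0}b(c)\,e\big(t(c)f(c)\big)\,dc\Big|\,d\mu(f)\lesssim\eta^{1/(100h)}.
\end{equation}
\end{proposition}

\subsection{Closeness on a short interval determines the jet}

\begin{lemma}\label{jetLem}
Let $J\subset J_0$ be an interval of length $\eta^r$, where $r\geq1$. Let $0\leq\ell\leq K$, and let $i$ be an integer with $1\leq i\leq\ell/r-10$. If $\mathcal S\subset\mathcal F^K_B(J_0)$ has diameter at most $2\eta^\ell$ with respect to $\Vert\cdot\Vert_J$, then $\mathcal S$ meets $O(1)$ cells of order $i$.
\end{lemma}
\begin{proof}
Let $g$ be the difference of two elements of $\mathcal S$, and let $c$ be the left endpoint of $J$. On $J$, the Taylor polynomial of $g$ at $c$ of degree $K-1$ differs from $g$ by $O(\eta^K)$, so it is $O(\eta^\ell)$. Rescaling $J$ and using the equivalence of norms on polynomials, we get
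\[
|g^{(n)}(c)|\lesssim\eta^{\ell-rn},\qquad0\leq n\leq K-1.
\]
If $n\leq i+4$, then $\ell-rn\geq6r\geq6$, and so $|g^{(n)}(c)|\lesssim\eta^6$. Since $|c-c_0|\leq\eta$, for $0\leq l<i$ we have
\[
|g^{(l)}(c_0)|\leq\sum_{j=0}^5|g^{(l+j)}(c)|\,\eta^j+O(\eta^6)\lesssim\eta^6.\qedhere
\]
\end{proof}

\subsection{Halving the degree}
For $0\leq u\leq h-5$, let $\mathcal J_u$ be the partition of $J_0$ into intervals of length $\eta^{2^u}$. These partitions are nested. Put
\[
\gamma_u=1-\frac{u}{2h}\in[1/2,1].
\]

\begin{lemma}\label{descentLem}
For each $0\leq u\leq h-5$ and each $J\in\mathcal J_u$, there is a set $G(J)\subset\operatorname{supp}\mu$ so that the following holds.
\begin{itemize}
\item[(i)] If $Q$ is a cell of order $i$ with $11\leq i\leq K$, if $g\in C(J)$, and if $\rho\geq\eta^K$, then
\begin{equation}\label{invariant}
\mu\{f\in G(J)\cap Q\colon\Vert f-g\Vert_J\leq\rho\}\lesssim\rho\,\eta^{\gamma_ui}.
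\end{equation}
\item[(ii)] We have
\[
\sum_{J\in\mathcal J_u}\frac{|J|}{\eta}\big(1-\mu(G(J))\big)\lesssim\eta^{1/(10h)}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on $u$. When $\rho>1/2$, the bound \eqref{invariant} follows from \eqref{cellHyp}, so we need only check it for $\rho\leq1/2$.

\medskip
\noindent{\bf Step 1: the case $u=0$.}
Let $G(J_0)=\operatorname{supp}\mu$, so that (ii) is trivial. Write $\rho=\eta^\ell$ and put $i'=\max(i,\lfloor\ell\rfloor-10)\leq K$. The set in \eqref{invariant} meets $O(1)$ cells of order $i'$. This is clear if $i'=i$, and otherwise it follows from Lemma \ref{jetLem} with $r=1$. By \eqref{cellHyp}, the set has measure $O(\eta^{3i'})$. Since $i\geq11$,
\[
3i'\geq(\ell-11)+2i\geq\ell+i.
\]
This proves (i).

\medskip
\noindent{\bf Step 2: the sets at level $u+1$.}
Suppose that the lemma holds for some $u<h-5$, and put $r=2^u$. Call a pair $(i,\rho)$ \emph{admissible} if $11\leq i\leq K$, if $\rho\in[\eta^K,1]$ is a power of $2$, and if
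\begin{equation}\label{admissible}
\rho\geq\eta^{4ri}.
\end{equation}
There are $O(\log(1/\eta))$ admissible pairs.

Let $J'\in\mathcal J_{u+1}$, and let $J\in\mathcal J_u$ be the interval containing it. We say that $f\in G(J)$ is \emph{$(i,\rho)$-heavy on $J'$} if
\[
\mu\{g\in G(J)\cap Q_i(f)\colon\Vert g-f\Vert_{J'}\leq\rho\}>\rho\,\eta^{\gamma_{u+1}i}.
\]
Let $G(J')$ be the set of $f\in G(J)$ that are not $(i,\rho)$-heavy on $J'$ for any admissible pair.

\medskip
\noindent{\bf Step 3: few functions are heavy.}
Fix $J\in\mathcal J_u$, an admissible pair $(i,\rho)$, and a cell $Q$ of order $i$. Let $\nu$ be the restriction of $\mu$ to $G(J)\cap Q$. We apply Lemma \ref{kakeyaLem} with $k=4i$. The condition $|J|^{k+1}\leq\rho$ follows from \eqref{admissible}. By the induction hypothesis, \eqref{ballCond} holds with $A=O(\eta^{\gamma_ui})$.

If $f\in G(J)\cap Q$ is $(i,\rho)$-heavy on $J'$, then $D(c,f)>\rho\eta^{\gamma_{u+1}i}$ for every $c\in J'$. By Markov's inequality,
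\[
\sum_{J'\subset J}\frac{|J'|}{|J|}\,\nu\{f\colon f\ \textrm{is $(i,\rho)$-heavy on}\ J'\}
\lesssim\rho^{-\eps}\Big(\frac{\rho\,\eta^{\gamma_ui}}{\rho\,\eta^{\gamma_{u+1}i}}\Big)^{1/(4i)}\Vert\nu\Vert
=\rho^{-\eps}\eta^{1/(8h)}\Vert\nu\Vert.
\]
Note that the final exponent does not depend on $i$. Take $\eps=1/(100hK)$, so that $\rho^{-\eps}\leq\eta^{-1/(100h)}$. Summing over the cells $Q$ and then over the admissible pairs, we obtain
\[
\sum_{J'\subset J}\frac{|J'|}{|J|}\,\mu\big(G(J)\setminus G(J')\big)\lesssim\eta^{1/(10h)}.
\]
Together with the induction hypothesis, this gives (ii) at level $u+1$.

\medskip
\noindent{\bf Step 4: all pairs are controlled by admissible ones.}
Let $J'\in\mathcal J_{u+1}$. Let $Q$, $i$, $g$, and $\rho\leq1/2$ be as in (i), and put
\[
\mathcal S=\{f\in G(J')\cap Q\colon\Vert f-g\Vert_{J'}\leq\rho\}.
\]
Let $\rho_1=\eta^\ell$ be the power of $2$ in $[2\rho,4\rho)$. Then $\eta^K\leq\rho_1\leq1$, and $\mathcal S$ has diameter at most $\rho_1$ on $J'$. Put
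\[
i'=\max\big(i,\ \lfloor\ell/(2r)\rfloor-10\big).
\]
We have $11\leq i'\leq K$ and $\ell/(2r)<i'+11\leq2i'$. Thus $(i',\rho_1)$ is admissible.

Since $|J'|=\eta^{2r}$, the set $\mathcal S$ meets $O(1)$ cells of order $i'$; again this is either trivial or a case of Lemma \ref{jetLem}. Let $Q'$ be one of these cells, and pick $f\in\mathcal S\cap Q'$. The function $f$ is not $(i',\rho_1)$-heavy on $J'$, and therefore
\[
\mu(\mathcal S\cap Q')\leq\rho_1\eta^{\gamma_{u+1}i'}\leq4\rho\,\eta^{\gamma_{u+1}i}.
\]
Summing over $Q'$ gives (i) at level $u+1$.
\end{proof}

\subsection{Proof of Proposition \ref{decayProp}}
Put $\delta=\eta^K$ and $u=h-5$. Each $J\in\mathcal J_u$ has length $\eta^{K/32}=\delta^{1/32}$. Apply Lemma \ref{jetLem} with $\ell=K$ and $r=K/32$. It shows that the functions in $\operatorname{supp}\mu$ that lie within $\delta$ of a given $g$ on $J$ meet $O(1)$ cells of order $22$. Since $\gamma_u\geq1/2$, Lemma \ref{descentLem}(i) gives
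\[
\mu\{f\in G(J)\colon\Vert f-g\Vert_J\leq\delta\}\lesssim\delta\,\eta^{11}.
\]
Now apply Lemma \ref{smoothingLem} to the restriction of $\mu$ to $G(J)$, with $k=63$, $p=4032$, $A=O(\eta^{11})$, and $\eps=1/K$. This is allowed because $|J|^{64}=\delta^2$. We get
\[
\int_{G(J)}\Big|\frac1{|J|}\int_Jb(c)\,e\big(t(c)f(c)\big)\,dc\Big|\,d\mu(f)\lesssim\eta^{10/4032}.
\]
For $f\notin G(J)$ we bound the inner average by $1$. Averaging over $J\in\mathcal J_u$ and using Lemma \ref{descentLem}(ii), we see that the left side of \eqref{decayConclusion} is $O(\eta^{10/4032}+\eta^{1/(10h)})$. Since $h\geq6$, this is $O(\eta^{1/(100h)})$.\qed

\section{Decoupling and the jets of sums of phases}\label{jetsSection}
We use the decoupling theorem of \cite{BDG16} for curves with nonvanishing torsion. The statement below is \cite[Lemma 3.6 and Corollary 3.7]{GLYZ21}, applied to exponentials.

\begin{theorem}[\cite{BDG16,GLYZ21}]\label{decouplingThm}
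Let $K\geq1$ and $m=K(K+1)$. Let $\Gamma\colon[1,2]\to\RR^K$ satisfy $\Vert\Gamma\Vert_{C^{K+1}}\leq B$ and $|\det(\Gamma',\ldots,\Gamma^{(K)})|\geq B^{-1}$. Let $X\geq2$, and let $\Omega\subset[1,2]$ be $X^{-1}$-separated. Then for every $\eps>0$ and every ball $U\subset\RR^K$ of radius $X^K$,
\[
\frac1{|U|}\int_U\Big|\sum_{x\in\Omega}e\big(\xi\cdot\Gamma(x)\big)\Big|^m d\xi\lesssim X^{m/2+\eps}.
\]
\end{theorem}

For $\mathbf x=(x_1,\ldots,x_m)\in[1,2]^m$, define
\[
f_{\mathbf x}(c)=\phi(x_1,c)+\cdots+\phi(x_m,c).
\]
Proposition \ref{decayProp} requires information about the first $i$ derivatives of $f_{\mathbf x}$ for every $i\leq K$. To get it, we complete these derivatives to a curve in $\RR^K$ with polynomial coordinates, and then sum over the possible values of the added coordinates. This is the classical way to pass from Vinogradov's system to a subsystem. For related arguments with non-integer powers, see \cite{AZ84,Pou21}.

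\begin{lemma}\label{sumJetsLem}
Let $\phi$ be a nondegenerate family of phases, and let $m=K(K+1)$. Let $X\geq2$, and let $\Omega\subset[1,2]$ be an arithmetic progression with difference $1/X$ and at least $X/2$ terms. Let $c_0\in I$, $1\leq i\leq K$, and $y\in\RR^i$. If $\mathbf x$ is uniformly distributed in $\Omega^m$, then
\[
\mathbb P\big(|f_{\mathbf x}^{(l)}(c_0)-y_l|\leq X^{-K}\ \textrm{for}\ 0\leq l<i\big)\lesssim X^{-iK/2}.
\]
The implicit constant depends only on $\phi$ and $K$.
\end{lemma}
\begin{proof}
Let $\beta=\min\Omega$, and define
\[
\Gamma(x)=\big(x-\beta,\ \ldots,\ (x-\beta)^{K-i},\ \phi(x,c_0),\ \partial_c\phi(x,c_0),\ \ldots,\ \partial_c^{i-1}\phi(x,c_0)\big).
\]
The matrix $(\Gamma',\ldots,\Gamma^{(K)})$ is block triangular. Its determinant is $\prod_{l\leq K-i}l!$ times the determinant in \eqref{nondeg} with $a=K-i+1$. By compactness, Theorem \ref{decouplingThm} applies with constants independent of $c_0$ and $\beta$.

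Choose a Schwartz function $\Psi\geq0$ on $\RR^K$ with $\Psi\geq1$ on $[-1,1]^K$, whose Fourier transform is supported in the unit ball. Write $Z=\Gamma(x_1)+\cdots+\Gamma(x_m)$, and let $U$ be the ball of radius $X^K$ about the origin. For each $z\in\RR^K$, Fourier inversion gives
\begin{equation}\label{fullConcentration}
\begin{split}
\mathbb P\big(|Z-z|_\infty\leq X^{-K}\big)&\leq\mathbb E\,\Psi\big(X^K(Z-z)\big)\\
&\lesssim\frac1{|U|}\int_U\Big|\frac1{\#\Omega}\sum_{x\in\Omega}e\big(\xi\cdot\Gamma(x)\big)\Big|^md\xi\lesssim X^{-m/2+\eps}.
\end{split}
\end{equation}
For $l\leq K-i$, the $l$-th coordinate of $Z$ lies in $X^{-l}\ZZ\cap[0,m]$, so it takes $O(X^l)$ values. Sum \eqref{fullConcentration} over the possible values of these coordinates. The probability in the lemma is then $O(X^{-d+\eps})$, where
\[
d=\sum_{l=1}^Kl-\sum_{l=1}^{K-i}l=\frac{i(2K-i+1)}2\geq\frac{iK}2+\frac12.
\]
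Take $\eps=1/2$.
\end{proof}

\section{Proof of Theorem \ref{maximalThm}}\label{maximalSection}
Let $h\geq6$ be the least integer for which $K=2^h$ satisfies $K^2\geq6\lambda$. Put
\[
m=K(K+1),\qquad\sigma_0=\frac1{100\,hKm}.
\]
We have $K\leq C\sqrt\lambda$ and $h\leq C\log\lambda$ for an absolute constant $C$. Hence there is an absolute constant $\kappa_0>0$ with
\begin{equation}\label{sigmaSize}
\frac{\sigma_0}2\geq\frac{\kappa_0}{\lambda^{3/2}\log\lambda}.
\end{equation}
We may suppose that $T$ is large in terms of $\phi$ and $\lambda$, since otherwise the trivial bound suffices.

\medskip
\noindent{\bf Step 1: choice of scales.}
Let $\eta$ be the power of $2$ with $\frac12T^{-1/K}<\eta\leq T^{-1/K}$. Since $T^{6/K^2}\leq N$, the integer $q=\lfloor NT^{-6/K^2}\rfloor$ is positive. Put $X=N/q$. Then $T^{6/K^2}\leq X\leq2T^{6/K^2}$, and so
\begin{equation}\label{scales}
\eta^{-K}\sim T,\qquad\eta^6\sim X^{-K}.
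\end{equation}
For a residue class $v$ modulo $q$, let
\[
\Omega_v=\{n/N\colon N<n\leq2N,\ n\equiv v\ (\mathrm{mod}\ q)\}.
\]
This is a progression with difference $1/X$ and at least $X/2$ terms. Define
\[
S_v(t,c)=\frac1{\#\Omega_v}\sum_{x\in\Omega_v}a_{Nx}\,e\big(t\phi(x,c)\big),\qquad S_v^*(c)=\sup_{T\leq|t|\leq2T}|S_v(t,c)|.
\]

\medskip
\noindent{\bf Step 2: one progression.}
We claim that
\begin{equation}\label{oneProgression}
\Vert S_v^*\Vert_{L^m(I)}\lesssim T^{-\sigma_0}.
\end{equation}
By continuity, the supremum may be taken over a countable dense set. So there is a measurable function $t(c)$ with $T\leq|t(c)|\leq2T$ and $|S_v(t(c),c)|\geq\frac12S_v^*(c)$. Choose a measurable function $b$ with $|b|=1$ and
\[
b(c)\,S_v(t(c),c)^m=|S_v(t(c),c)|^m.
\]
Let $J_0\subset I$ be a closed interval of length $\eta$. Let $\mu$ be the distribution of $f_{\mathbf x}|_{J_0}$ for $\mathbf x$ uniform in $\Omega_v^m$. Expanding the $m$-th power and using $|a_n|\leq1$, we get
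\begin{equation}\label{expanded}
\frac1\eta\int_{J_0}S_v^*(c)^m\,dc\leq2^m\int\Big|\frac1\eta\int_{J_0}b(c)\,e\big(t(c)f(c)\big)\,dc\Big|\,d\mu(f).
\end{equation}
By \eqref{scales}, a cube of side $\eta^6$ in $\RR^i$ is covered by $O(1)$ cubes of side $X^{-K}$. Lemma \ref{sumJetsLem} therefore shows that each cell of order $i\leq K$ has measure $O(X^{-iK/2})=O(\eta^{3i})$. Thus the hypotheses of Proposition \ref{decayProp} hold with a constant $B$ that depends only on $\phi$ and $K$, and \eqref{expanded} is $O(\eta^{1/(100h)})$. Covering $I$ by $O(1/\eta)$ such intervals, we obtain
\[
\int_IS_v^*(c)^m\,dc\lesssim T^{-1/(100hK)},
\]
which is \eqref{oneProgression}.

\medskip
\noindent{\bf Step 3: all progressions and all endpoints.}
For fixed $N'\in[N,2N]$, apply \eqref{oneProgression} with the coefficients $a_n1_{n\leq N'}$, multiply by $\#\Omega_v$, and sum over $v$. This gives
\[
\Big\Vert\sup_{T\leq|t|\leq2T}\Big|\sum_{N<n\leq N'}a_n\,e\big(t\phi(n/N,\cdot)\big)\Big|\ \Big\Vert_{L^m(I)}\lesssim NT^{-\sigma_0}.
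\]
Let $R=\lceil T^{\sigma_0}\rceil$, and note that $R\lesssim N$. Moving $N'$ to the nearest of the points $N+jN/R$, $0\leq j\leq R$, changes the sum by $O(N/R)$. Hence
\[
\Vert M_{N,T}\Vert_{L^m(I)}\lesssim R^{1/m}NT^{-\sigma_0}+N/R\lesssim NT^{-\sigma_0/2}.
\]
The theorem follows from \eqref{sigmaSize} and H\"older's inequality.\qed

\section{Proofs of Theorem \ref{mainThm} and Corollary \ref{discrepancyCor}}\label{finalSection}

\begin{proof}[Proof of Theorem \ref{mainThm}]
We may suppose that $|a_n|\leq1$. It suffices to treat almost every $c$ in a compact interval $I$ that contains no nonnegative integer. By Example \ref{monomialExample}, Theorem \ref{maximalThm} applies to $\phi(x,c)=x^c$ on $I$.

Let $\Lambda\geq2$ be an integer, and put $\tau=\kappa_0/(2\Lambda^{3/2}\log\Lambda)$. Summing over $N=2^j$ with $j\geq1$ and over $T=2^l\leq N^\Lambda$ with $l\geq0$, we have
\[
\int_I\sum_{N,T}\Big(\frac{T^\tau M_{N,T}(c)}{N\log N}\Big)^2dc\lesssim\sum_{j\geq1}\sum_{l\geq0}j^{-2}\,2^{-2l\tau}<\infty.
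\]
Thus for almost every $c\in I$ and every integer $\Lambda\geq2$, there is a constant $C$ so that
\begin{equation}\label{dyadicBound}
M_{N,T}(c)\leq C\,T^{-\tau}N\log N
\end{equation}
for all these $N$ and $T$. Fix such a $c$.

Now let $\lambda,N,N',t$ be as in the theorem, and take $\Lambda=\lceil\lambda\rceil+1\leq2\lambda$. We may suppose that $N$ and $|t|N^c$ are large in terms of $c$ and $\lambda$, since \eqref{mainBound} is otherwise trivial. Let $N_0$ be the power of $2$ with $N_0\leq N<2N_0$. The sum in \eqref{mainBound} is a signed combination of at most three sums over intervals $(N_1,N_1']$, where $N_1\in\{N_0,2N_0\}$ and $N_1'\leq2N_1$. In each of them,
\[
tn^c=(tN_1^c)\,\phi(n/N_1,c),\qquad|t|N_1^c\sim_c|t|N^c,\qquad1\leq|t|N_1^c\leq N_1^\Lambda.
\]
So \eqref{dyadicBound} gives \eqref{mainBound} with $\tau$ in place of $\sigma(\lambda)$. Since $\Lambda\leq2\lambda$, we have $\tau\geq\sigma(\lambda)$ if $\kappa=\min(\kappa_0/12,\,1/2)$.
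\end{proof}

\begin{proof}[Proof of Corollary \ref{discrepancyCor}]
Let $(a_n)$ be either the constant sequence $1$ or the indicator function of the primes. Let $c>1$ be an exponent for which the conclusion of Theorem \ref{mainThm} holds for both sequences. Put $\lambda=c+2$ and $\theta=c\,\sigma(\lambda)\leq1/2$.

Let $N$ be large in terms of $\alpha$. If $1\leq j\leq N^{1/2}\leq N_1\leq N$, then
\[
1\leq|\alpha|N_1^c\leq j|\alpha|N_1^c\leq N_1^\lambda.
\]
Splitting $(N^{1/2},N]$ into dyadic ranges and applying \eqref{mainBound} with $t=j\alpha$, we obtain
\[
\Big|\sum_{n\leq N}a_n\,e(j\alpha n^c)\Big|\lesssim_{\alpha,c}N^{1/2}+N^{1-\theta}\log N,\qquad1\leq j\leq N^{1/2}.
\]
By the Erd\H{o}s--Tur\'an inequality \cite[Chapter 1]{Mon94} and Chebyshev's lower bound for the number of primes, both discrepancies are $O_{\alpha,c}(N^{-\theta}(\log N)^3)$. Finally, $\theta$ is at least an absolute constant times $1/(\sqrt c\,\log2c)$.
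\end{proof}

\end{document}
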